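\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Obs}[Theorem]{Remark}
\newtheorem*{thm-intro}{Theorem}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\B{\mathbb{B}}
\def\sF{\mathscr{F}}
\def\sG{\mathscr{G}}
\def\D{\mathcal{D}}
\def\U{\mathcal{U}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}

\title[Ergodic regular foliations on simply connected manifolds]
{Ergodic regular foliations of every rank on simply connected projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $k\ge1$ we construct simply connected complex projective manifolds with a regular, purely transcendental foliation of rank $k$. Almost every leaf is a dense copy of the unit ball, and the union of the compact leaves is also dense. For $k\ge2$ the foliation is of general type and its tangent bundle is stable. For $k=1$ its canonical bundle is nef but not numerically equivalent to an effective $\Q$-divisor. Thus abundance fails for regular foliations even on simply connected manifolds.
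\end{abstract}

\maketitle

\section{Introduction}

Foliations without singular points are rare on projective manifolds. The classical ones with transcendental leaves include linear foliations on tori, suspensions, turbulent foliations, and homogeneous foliations over locally symmetric varieties. These constructions start from an infinite fundamental group. On a simply connected projective surface, Brunella's classification \cite{Br} shows that every regular foliation is a fibration.

Touzet conjectured that a regular foliation on a rationally connected manifold is algebraically integrable, and Druel proved this for weak Fano manifolds \cite{Dr}. Druel, Pereira, Pym and Touzet recently extended the codimension one case of that theorem to foliations with small singular set \cite{DPPT}. Fassarella, Mendson, dos Santos and Touzet studied the analogous problem in positive characteristic \cite{FMST}, and Cascini and Spicer constructed minimal models for regular codimension one foliations of general type \cite{CS}.

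In this work we ask how much of this rigidity is forced by simple connectedness. Can a simply connected projective manifold carry a regular foliation of general type and higher rank with no algebraic part? Can it carry a regular foliation for which abundance fails? We have not found examples of either kind in the literature. Hilbert modular foliations violate abundance \cite{Mc}, but on simply connected surfaces they are singular. We answer both questions affirmatively.

\begin{thm-intro}
Let $k\ge1$ and $n\ge 2k+1$. There exist a simply connected, uniruled projective manifold $X$ of dimension
$$ N=k+(k+1)(n-2k)+\frac{k(k+1)}{2} $$
and a regular foliation $\sF$ of rank $k$ on $X$ such that:
\begin{enumerate}
\item $\sF$ is ergodic, and almost every leaf is dense in the Euclidean topology;
\item almost every leaf is biholomorphic to the unit ball $\B^k$, so that $\sF$ is purely transcendental;
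\item the union of the compact leaves is dense.
\end{enumerate}
\end{thm-intro}

The behaviour of the canonical bundle $K_\sF$ depends on the rank.

\begin{thm-intro}
Let $(X,\sF)$ be one of the foliated manifolds constructed for the previous theorem.
\begin{enumerate}
\item If $k\ge2$, then $K_\sF$ is nef and big, and $T_\sF$ is $\mu$-stable with respect to $K_\sF$.
\item If $k=1$, then $K_\sF$ is nef of numerical dimension $N-1$, and it is not numerically equivalent to any effective $\Q$-divisor.
\end{enumerate}
\end{thm-intro}

In particular, counterexamples to abundance of this kind exist in every even dimension $N\ge4$. Stability shows that the examples of higher rank are not sums of foliations of smaller rank.

These results do not settle Touzet's conjecture. Our manifolds are fibred in rational homogeneous varieties over a simply connected base, and we do not claim that any of them is rationally connected.

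The construction starts from a compact quotient $M$ of the Lie ball. The manifold of isotropic $k$-planes tangent to $M$ has a tautological foliation. For $k=1$ it is Mok's characteristic bundle \cite{Mok}, foliated by the lifts of the null geodesics. We kill the fundamental group by dividing by reflections. Such a quotient would normally make the foliation singular, but an isotropic subspace preserved by a reflection is fixed pointwise. The fixed locus is therefore a union of leaves, and it can be blown up without creating singularities.

The local argument is given in Section \ref{sec:inv}, the homogeneous model in Section \ref{sec:flags}, and the lattice in Section \ref{sec:lattice}. The two theorems are proved in Sections \ref{sec:dyn} and \ref{sec:can}, respectively.

\section{Regular foliations and involutions}\label{sec:inv}

\subsection{Notation}

A \emph{regular foliation} $\sF$ of rank $k$ on a complex manifold $X$ is given by a rank $k$ subbundle $T_\sF\subset TX$ closed under the Lie bracket. Its \emph{canonical bundle} is $K_\sF=\det(T_\sF)^\vee$.

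Assume that $X$ is projective. We call $\sF$ \emph{ergodic} if every Borel set which is a union of leaves has zero or full Lebesgue measure. We call it \emph{purely transcendental} if the algebraic curves tangent to $\sF$ do not cover a nonempty Zariski open subset of $X$. It is \emph{of general type} if $K_\sF$ is big.

\subsection{Quotients by involutions}

\begin{Lemma}\label{quotient}
Let $\sG$ be a regular foliation on a connected complex manifold $Y$. Let $\iota$ be a nontrivial holomorphic involution preserving $\sG$, with fixed locus $Z$. Assume that $d\iota$ is the identity on $T_\sG$ at every point of $Z$. Let $\beta:\widehat Y\to Y$ be the blow-up of $Z$, and let $\rho:\widehat Y\to X$ be the quotient by the lift of $\iota$.

Then $Z$ is a union of leaves, $X$ is smooth, and $\sG$ induces a regular foliation $\sF$ on $X$ with
$$ \rho^*T_\sF\simeq\beta^*T_\sG. $$
\end{Lemma}

\begin{proof}
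Take $p\in Z$ and coordinates $(x,y)$ centred at $p$ in which the leaves are given by $y=\mathrm{const}$. The involution acts on the ring $\C\{y\}$ of germs of first integrals. By averaging, we may assume that $y=(y^+,y^-)$ with $\iota^*y^\pm=\pm y^\pm$.

By hypothesis, $x$ and $(x+\iota^*x)/2$ have the same differential on $T_{\sG,p}$. We may therefore also assume that $x$ is invariant, so that
$$ \iota(x,y^+,y^-)=(x,y^+,-y^-). $$
Hence $Z=\{y^-=0\}$ near $p$, and $Z$ is a union of leaves.

On a standard chart of $\widehat Y$ we have $y^-=(s,su_2,\dots,su_c)$. The involution changes the sign of $s$ and fixes $x$, $y^+$ and $u$. Thus $(x,y^+,s^2,u)$ are coordinates on $X$.

On each of $Y$, $\widehat Y$ and $X$, the fields $\partial/\partial x_i$ span a regular foliation, and $d\beta$ and $d\rho$ identify these frames. Away from the exceptional divisor, $\beta$ is an isomorphism and $\rho$ is \'etale. The local foliations on $X$ agree there with the one induced by $\sG$, so they glue.
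\end{proof}

\section{Isotropic flags over the Lie ball}\label{sec:flags}

Fix $k\ge1$ and $n\ge2k+1$. Let $V$ be a real vector space with a symmetric bilinear form $q$ of signature $(n,2)$, and let $G=\SO_0(V,q)$. Extend $q$ bilinearly to $V_\C$ and set $h(v,w)=q(v,\bar w)$. The word \emph{isotropic} always refers to $q$.

The isotropic lines $\ell\subset V_\C$ on which $h$ is negative correspond to the oriented negative definite planes in $V$. They form two contractible complex manifolds, exchanged by conjugation. Let $\D$ be one of them; this is the Lie ball of dimension $n$.

\subsection{The tautological foliation}

Consider the complex manifold
$$ \U=\{(\ell,W)~|~\ell\in\D,\ \ell\subset W\subset V_\C,\ W \text{ isotropic},\ \dim W=k+1\}. $$
For $\ell\in\D$, the space $(\ell\oplus\bar\ell)^\perp$ is the complexification of a positive definite real space of dimension $n$. If $(\ell,W)\in\U$, then
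\begin{equation}\label{split}
W=\ell\oplus S,\qquad S=W\cap(\ell\oplus\bar\ell)^\perp,
\end{equation}
and this sum is $h$-orthogonal. The fibre of $\U\to\D$ is therefore the orthogonal Grassmannian
$$ \OG(k,n)=\SO(n)/\bigl(\mathrm U(k)\times\SO(n-2k)\bigr), $$
which is a rational homogeneous variety. It follows that $\U$ is connected and simply connected. Moreover, $G$ acts transitively on $\U$ with compact stabilizers.

The map $(\ell,W)\mapsto W$ exhibits $\U$ as an open subset of a $\P^k$-bundle over $\OG(k+1,n+2)$. Its fibres define a $G$-invariant regular foliation $\sG$ of rank $k$, with
\begin{equation}\label{tangent}
T_\sG=\Hom(\ell,W/\ell),\qquad \det T_\sG=\ell^{-(k+1)}\otimes\det W.
\end{equation}
We give $T_\sG$ the invariant Hermitian metric induced by $-h$ on $\ell$ and by $h$ on $S\simeq W/\ell$. Fix a base point $o=(\ell_0,W_0)$.

\begin{Lemma}\label{leaves}
Every leaf of $\sG$ is a ball $\B^k$ with its complex hyperbolic metric. There is a closed subgroup $H\simeq\SU(k,1)$ of $G$ such that the leaves are the sets $gH\cdot o$, with $g\in G$.
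\end{Lemma}

\begin{proof}
By \eqref{split}, the form $h$ has signature $(k,1)$ on $W$. The negative lines in $W$ form a ball. They are isotropic, and they lie in $\D$ because the ball is connected. This proves the first claim.

Since $h$ is nondegenerate on $W_0$, we have $W_0\cap\overline W_0=0$, and $q$ pairs $W_0$ perfectly with $\overline W_0$. Extend each $u\in\SU(W_0,h)$ by $\bar u$ on $\overline W_0$ and by the identity on $(W_0\oplus\overline W_0)^\perp$. This embeds the connected group $\SU(W_0,h)$ in $G$. Its image $H$ acts transitively on the leaf through $o$.
\end{proof}

\subsection{Curvature of the canonical bundle}

Choose $e_0\in\ell_0$ with $h(e_0,e_0)=-1$, and an $h$-orthonormal basis $e_1,\dots,e_k$ of the summand $S$ of $W_0$. Choose also a real orthonormal basis $f_1,\dots,f_{n-2k}$ of $(W_0\oplus\overline W_0)^\perp$. Put $\epsilon_0=-1$ and $\epsilon_i=1$ for $i\ge1$.

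Every isotropic subspace $W$ near $W_0$ has a unique basis of the form
$$ w_i=e_i+\sum_a b_{ia}f_a+\sum_{j=0}^k\epsilon_j\Bigl(c_{ij}-\frac12\sum_a b_{ia}b_{ja}\Bigr)\bar e_j,
\qquad 0\le i\le k, $$
where $c_{ij}=-c_{ji}$. A line $\ell\subset W$ near $\ell_0$ is spanned by $v=w_0+\sum_{i\ge1}x_iw_i$. The $x_i$, the $b_{ia}$, and the $c_{ij}$ with $i<j$ are holomorphic coordinates at $o$. In particular, $\dim\U=N$.

We group the coordinates as follows:
$$ b_0=(b_{0a}),\quad b'=(b_{ia})_{i\ge1},\quad c_0=(c_{0j})_{j\ge1},\quad c'=(c_{ij})_{1\le i<j}. $$

\begin{Prop}\label{curvature}
Let $\theta$ be the Chern form of $K_\sG$. If $k\ge2$, then $\theta$ is positive. If $k=1$, then $\theta$ is semipositive of constant rank $N-1$, and its kernel at $o$ is spanned by $\partial/\partial c_{01}$.
\end{Prop}

\begin{proof}
By \eqref{tangent}, we have $\theta=\frac{i}{2\pi}\partial\bar\partial\varphi$, where
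$$ \varphi=\log\bigl|\det\bigl(h(w_i,w_j)\bigr)\bigr|-(k+1)\log\bigl(-h(v,v)\bigr). $$
We compute modulo terms of order three. First,
$$ h(w_i,w_j)\equiv\epsilon_i\delta_{ij}+\sum_a b_{ia}\bar b_{ja}+\sum_l\epsilon_l c_{il}\bar c_{jl}. $$
It follows that
\begin{align*}
\log\bigl|\det\bigl(h(w_i,w_j)\bigr)\bigr|&\equiv-|b_0|^2+|b'|^2-2|c_0|^2+2|c'|^2,\\
-h(v,v)&\equiv1-|x|^2-|b_0|^2-|c_0|^2.
\end{align*}
Therefore
$$ \varphi\equiv(k+1)|x|^2+k|b_0|^2+(k-1)|c_0|^2+|b'|^2+2|c'|^2. $$
This proves the claims at $o$. They hold everywhere because $\theta$ is $G$-invariant.
\end{proof}

\begin{Lemma}\label{null}
If $k=1$, there is $\xi\in\mathrm{Lie}(G)$ such that $\xi\cdot o\in\ker\theta_o$ and $\{\exp(t\xi)\}_{t\in\R}$ is a closed noncompact subgroup of $G$.
\end{Lemma}

\begin{proof}
Define a real endomorphism of $V$ by
$$ \xi e_0=\bar e_1,\quad \xi e_1=\bar e_0,\quad \xi\bar e_0=e_1,\quad \xi\bar e_1=e_0,\quad \xi f_a=0. $$
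It is skew for $q$, since $q(\xi e_0,e_1)+q(e_0,\xi e_1)=1-1=0$, and the remaining conditions are conjugate to this one or trivial. It is diagonalizable with eigenvalues $0$ and $\pm1$, so it generates a closed noncompact subgroup. Finally, the tangent vector $\xi\cdot o$ has $c_{01}$-component $1$, and its other holomorphic components vanish.
\end{proof}

\subsection{Reflections}

By a \emph{reflection} we mean the orthogonal reflection in a vector $w\in V$ with $q(w,w)>0$. It fixes a negative definite plane pointwise. Hence it preserves $\D$ and acts holomorphically on $(\U,\sG)$.

\begin{Lemma}\label{reflection}
The fixed locus in $\U$ of the reflection $r$ in $w$ is
$$ \{(\ell,W)\in\U~|~W\subset w^\perp\}. $$
It is a nonempty submanifold of codimension $k+1$, and $r$ is the identity on every leaf which meets it.
\end{Lemma}

\begin{proof}
If $r$ preserves $W$, then $W=(W\cap w^\perp)\oplus(W\cap\C w)$. The second summand is zero, because $W$ is isotropic and $w$ is not. Thus $r$ is the identity on $W$, and therefore on the corresponding leaf. The converse inclusion is clear.

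The real hyperplane $w^\perp$ has signature $(n-1,2)$, and $n-1\ge2k$. By \eqref{split}, it therefore contains flags belonging to $\U$. A dimension count in the orthogonal Grassmannians gives the codimension.
\end{proof}

\section{A lattice generated by reflections}\label{sec:lattice}

Lemma \ref{reflection} does not extend to the product of two commuting reflections, whose $(-1)$-eigenspace contains isotropic vectors. We therefore need a lattice whose mirrors are pairwise disjoint.

From now on $V=\R^{n+2}$, $R=\Z[\sqrt2]$, and
$$ q(z,z)=z_1^2+\dots+z_n^2-\sqrt2\,(z_{n+1}^2+z_{n+2}^2). $$
The Galois conjugate of $q$ is positive definite. By the theorems of Borel--Harish-Chandra \cite{BHC} and Mostow--Tamagawa \cite{MT}, the group $\mathrm O(q,R)$ is discrete and cocompact in $\mathrm O(V,q)$.

We will use Margulis' normal subgroup theorem \cite[Chapter IV]{Ma} in the following form. Let $\Lambda$ be a lattice in a connected simple Lie group with finite centre and real rank at least $2$. Then every normal subgroup of $\Lambda$ is either finite and central, or of finite index. This applies to $G$, since $n\ge3$.

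\begin{Prop}\label{lattice}
There is a subgroup $\Gamma\subset\mathrm O(q,R)$ of finite index such that:
\begin{enumerate}
\item[(i)] $\Gamma$ is generated by reflections;
\item[(ii)] every nontrivial element of finite order in $\Gamma$ is a reflection;
\item[(iii)] $\Gamma_0=\Gamma\cap G$ is torsion free and has index $2$ in $\Gamma$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\Lambda$ be the group of elements of $\mathrm O(q,R)\cap G$ which are congruent to the identity modulo $3$. It embeds in the level $3$ subgroup of $\mathrm{GL}_{2n+4}(\Z)$, so it is torsion free by Minkowski's lemma.

Let $r$ be the reflection which changes the sign of $z_1$. It normalizes $\Lambda$, so $\Delta=\Lambda\cup\Lambda r$ is a group. This group preserves $\D$.

Let $g\in\Delta$ be a nontrivial element of finite order. Then $g\in\Lambda r$ and $g^2\in\Lambda$, so that $g^2=1$ and $g\equiv r$ modulo $3$. The ideal $3R$ is prime, and $(1-g)/2$ is an idempotent matrix over the local ring $R_{(3)}$. Its rank equals the rank of its reduction modulo $3$, which is $1$.

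Thus $g$ is the orthogonal reflection in a nonisotropic vector $w\in V$. If $q(w,w)$ were negative, $g$ would reverse the orientation of a negative definite plane containing $w$, and it would not preserve $\D$. Hence $g$ is a reflection in our sense.

Let $\Gamma$ be the subgroup generated by all the reflections in $\Delta$. Properties (i), (ii) and (iii) are now clear, with $\Gamma_0=\Gamma\cap\Lambda$. Moreover, $\Gamma$ is normal in $\Delta$, so $\Gamma_0$ is normal in $\Lambda$.

By Margulis' theorem, $\Gamma_0$ is either trivial or of finite index in $\Lambda$. In the first case $\Gamma=\{1,r\}$, and $\Lambda$ commutes with $r$. By the Borel density theorem \cite{Bo}, $G$ would then commute with $r$. This is impossible, because $G$ acts irreducibly on $V$.
\end{proof}

\section{Construction of the foliated manifolds}\label{sec:constr}

The group $\Gamma$ acts properly discontinuously on $\D$ and on $\U$, and $\Gamma_0$ acts freely. Set
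$$ M=\Gamma_0\backslash\D,\qquad Y=\Gamma_0\backslash\U. $$
The compact manifold $M$ is projective by Kodaira's embedding theorem. Since $T_\ell\D=\Hom(\ell,\ell^\perp/\ell)$, the manifold $Y$ is a closed submanifold of the Grassmann bundle of $k$-planes in $TM$. Hence $Y$ is projective too.

The foliation $\sG$, its metric and the form $\theta$ descend to $Y$, and we keep the same names for them. Let $\iota$ be the involution of $Y$ which generates $\Gamma/\Gamma_0$, and let $Z$ be its fixed locus.

\begin{Theorem}\label{construction}
The involution $\iota$ satisfies the hypothesis of Lemma \ref{quotient}, and $Z$ has codimension $k+1$. The resulting manifold $X$ is projective, uniruled and simply connected.
\end{Theorem}

\begin{proof}
Let $\widetilde Z\subset\U$ be the preimage of $Z$. Every point of $\widetilde Z$ is fixed by some $g\in\Gamma\setminus\Gamma_0$. As the action is properly discontinuous, $g$ has finite order. It is then a reflection, by Proposition \ref{lattice}. The first two claims follow from Lemma \ref{reflection}.

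The manifold $X$ is a finite quotient of the projective manifold $\widehat Y$, so it is projective. The general fibre of the natural map $X\to M/\iota$ is $\OG(k,n)$, so $X$ is uniruled.

Let $\widehat\U$ be the blow-up of $\U$ along $\widetilde Z$. It is simply connected, because $\U$ is, and $X=\Gamma\backslash\widehat\U$.

Armstrong's theorem \cite{Ar} states the following for a properly discontinuous action of a group $\Gamma$ on a simply connected manifold. The fundamental group of the orbit space is the quotient of $\Gamma$ by the subgroup generated by the elements which have a fixed point.

Each reflection in $\Gamma$ has a nonempty fixed locus in $\U$. It acts by $-1$ on the normal bundle of this locus, so it fixes the exceptional divisor above it pointwise. Since the reflections generate $\Gamma$, we conclude that $\pi_1(X)=1$.
\end{proof}

For the rest of the paper, $\sF$ is the regular foliation on $X$ given by Lemma \ref{quotient}. Thus we have
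\begin{equation}\label{diagram}
Y\xleftarrow{\ \beta\ }\widehat Y\xrightarrow{\ \rho\ }X,\qquad \rho^*T_\sF\simeq\beta^*T_\sG.
\end{equation}
Let $X^\circ\subset X$ be the complement of the image of the exceptional divisor. It is a dense open union of leaves, and $Y\setminus Z\to X^\circ$ is an \'etale double cover which maps leaves onto leaves.

\section{Dynamics of the leaves}\label{sec:dyn}

Moore's theorem \cite{Mo} states that if $\Lambda$ is a lattice in a connected simple Lie group $G$ with finite centre, then every closed noncompact subgroup of $G$ acts ergodically on $\Lambda\backslash G$.

\begin{Prop}\label{ergodic}
The foliation $\sF$ is ergodic, and almost every leaf is dense.
\end{Prop}

\begin{proof}
Consider the fibre bundle
$$ \Gamma_0\backslash G\to Y,\qquad \Gamma_0g\mapsto\Gamma_0g\cdot o. $$
By Lemma \ref{leaves}, the preimage of a union of leaves is invariant under right multiplication by the noncompact group $H$. Moore's theorem shows that $\sG$ is ergodic on $Y$. Since $Z$ and $X\setminus X^\circ$ have measure zero, $\sF$ is also ergodic.

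Take a countable basis of nonempty open subsets of $X$. The union of the leaves meeting one of these sets is open and nonempty, so it has full measure. Hence almost every leaf meets all of them.
\end{proof}

\begin{Prop}\label{balls}
Almost every leaf of $\sF$ is biholomorphic to $\B^k$. In particular, $\sF$ is purely transcendental.
\end{Prop}

\begin{proof}
Every isotropic line is an intersection of isotropic subspaces of dimension $k+1$. An orthogonal transformation which acts trivially on $\OG(k+1,n+2)$ therefore fixes every isotropic line, and must be $\pm1$. By Proposition \ref{lattice}, $-1\notin\Gamma$.

It follows that, outside a countable union of proper subvarieties, a point $W\in\OG(k+1,n+2)$ has trivial stabilizer in $\Gamma$. The corresponding leaf in $\U$ avoids $\widetilde Z$ and maps bijectively onto a leaf of $\sF$. The first claim now follows from Lemma \ref{leaves}.

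Since $\sF$ is regular, the normalization of an irreducible projective curve tangent to $\sF$ maps holomorphically to a single leaf. This leaf cannot be a ball, by the maximum principle. Hence the union of all such curves has measure zero.
\end{proof}

\begin{Prop}\label{compact}
The union of the compact leaves of $\sF$ is dense in $X$.
\end{Prop}

\begin{proof}
Let $u_1,\dots,u_{n+2}$ be the standard basis of $V$. We may choose the base point $o$ so that
$$ W_0=\langle\, u_{n+1}\pm iu_{n+2},\ u_1+iu_2,\ \dots,\ u_{2k-1}+iu_{2k}\,\rangle, $$
where the sign is such that the first vector spans a line of $\D$.

Then $H$ is the group of real points of a subgroup of $\SO(q)$ defined over $\Q(\sqrt2)$. The same is true of $gHg^{-1}$ for every $g\in G$ with entries in $\Q(\sqrt2)$. The Galois conjugate group is compact, because it preserves a definite form.

By \cite{BHC,MT}, the arithmetic subgroup $\Gamma_0\cap gHg^{-1}$ is cocompact in $gHg^{-1}$. The image of the leaf $gH\cdot o$ in $Y$ is therefore compact.

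The Cayley transform shows that the elements $g$ as above are dense near the identity. They form a subgroup, so they are dense in $G$. Thus the compact leaves of $\sG$ have dense union in $Y$. Those not contained in $Z$ are disjoint from $Z$, and they still have dense union. Their images are compact leaves of $\sF$.
\end{proof}

Theorem \ref{construction} and Propositions \ref{ergodic}, \ref{balls} and \ref{compact} together prove the first theorem of the Introduction.

\section{The canonical and tangent bundles}\label{sec:can}

By Proposition \ref{curvature}, the bundle $K_\sG$ is ample on $Y$ when $k\ge2$. It is nef of numerical dimension $N-1$ when $k=1$. In display \eqref{diagram}, the map $\beta$ is birational and $\rho$ is finite. Hence $K_\sF$ is nef and has the same numerical dimension as $K_\sG$.

\subsection{Foliations of rank at least two}

Slopes on $X$ are computed against $K_\sF^{N-1}$.

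\begin{Theorem}\label{stable}
If $k\ge2$, then $K_\sF$ is nef and big, and $T_\sF$ is $\mu$-stable.
\end{Theorem}

\begin{proof}
The first claim was observed above. We begin by proving that $T_\sG$ is $\mu$-stable on $Y$ with respect to $K_\sG$.

The stabilizer of $o$ contains a copy of $\mathrm U(k)$ which acts irreducibly on $T_{\sG,o}$. The mean curvature of $T_\sG$ with respect to the K\"ahler form $\theta$ is a $G$-invariant endomorphism. By Schur's lemma it is a constant scalar, so $T_\sG$ is Hermite--Einstein.

By the Kobayashi--L\"ubke theorem \cite[Chapter V]{Ko}, a Hermite--Einstein bundle on a compact K\"ahler manifold is an orthogonal direct sum of $\mu$-stable holomorphic subbundles. These summands are parallel for the Chern connection. On the universal cover of a leaf, they give a parallel decomposition of the tangent bundle of complex hyperbolic space. The holonomy of that space is $\mathrm U(k)$, so there is only one summand.

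Now let $A\subset T_\sF$ be a coherent subsheaf with $0<\mathrm{rk}\,A<k$. Its pull-back to $Y\setminus Z$ extends to a coherent subsheaf $A'\subset T_\sG$. The line bundles $\rho^*\det A$ and $\beta^*\det A'$ differ by a $\beta$-exceptional divisor. Such a divisor has intersection number zero with $(\beta^*K_\sG)^{N-1}$, because $Z$ has codimension at least $2$.

Since $\rho$ has degree $2$, we obtain
$$ 2\mu(A)=\mu(A')<\mu(T_\sG)=2\mu(T_\sF). \qedhere $$
\end{proof}

\subsection{Foliations by curves}

Now let $k=1$, so that $N=2n-2$ with $n\ge3$. The vanishing of sections on $Y$ is obtained by the method of Mok's metric rigidity theorem \cite{Mok}, which combines an integral formula on the characteristic bundle with Moore's theorem. We include the argument.

\begin{Theorem}\label{nonabundant}
If $k=1$, then $K_\sF$ is nef of numerical dimension $N-1$, and it is not numerically equivalent to any effective $\Q$-divisor.
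\end{Theorem}

\begin{proof}
We first show that $H^0(Y,K_\sG^{\otimes m})=0$ for all $m\ge1$. Let $s$ be a section, and let $\nabla$ be the Chern connection. Then
$$ i\partial\bar\partial|s|^2=i\{\nabla s,\nabla s\}-2\pi m\,|s|^2\,\theta. $$
Multiply by the closed form $\theta^{N-1}$ and integrate over $Y$. Since $\theta^N=0$, Stokes' theorem gives
$$ \int_Y i\{\nabla s,\nabla s\}\wedge\theta^{N-1}=0. $$

The form $\theta$ is semipositive of rank $N-1$. At each point, the integrand is therefore a positive multiple of $|\nabla_\eta s|^2$, where $\eta$ spans $\ker\theta$. It follows that $d|s|^2$ vanishes on $\ker\theta$.

Consider the continuous function $\Gamma_0g\mapsto|s|^2(g\cdot o)$ on $\Gamma_0\backslash G$. As $\ker\theta$ is $G$-invariant, this function is invariant under right multiplication by the subgroup $\exp(t\xi)$ of Lemma \ref{null}. By Moore's theorem it is constant. A nonzero holomorphic section of constant norm would force $\theta=0$, so $s=0$.

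By \eqref{diagram}, there is an injection
$$ H^0(X,K_\sF^{\otimes m})\hookrightarrow H^0(\widehat Y,\beta^*K_\sG^{\otimes m})=H^0(Y,K_\sG^{\otimes m}). $$
Hence no positive multiple of $K_\sF$ is effective.

Finally, $X$ is simply connected, so numerical equivalence of $\Q$-divisors on $X$ coincides with $\Q$-linear equivalence. This proves the last claim.
\end{proof}

Theorems \ref{stable} and \ref{nonabundant} prove the second theorem of the Introduction.

\begin{Obs}\rm
The smallest example has $(k,n)=(1,3)$. It is a simply connected fourfold with a regular foliation by curves, and the general fibre of $X\to M/\iota$ is a conic. The smallest example of general type has $(k,n)=(2,5)$, and it is a foliation of rank $2$ on a manifold of dimension $8$. All the foliations constructed here have codimension at least $3$.
\end{Obs}

\end{document}
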